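# A linear kernel for Euler genus: constant-factor approximation and linear-size excluded minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of Euler genus $g$ has a minor with $O(g)$ edges and the same Euler genus, and that such a minor can be found in linear time, with constants independent of $g$. This gives a constant-factor approximation algorithm for Euler genus, the optimal bound $\Theta(g)$ on the size of the excluded minors of nonorientable surfaces, and an exact algorithm running in time $2^{O(g)}+O(n)$. For orientable genus we give an $O(\sqrt{\log n})$-approximation, and we show that no constant factor is achievable under the Unique Games Conjecture.

## 1. Introduction

Write $\mathrm{eg}(G)$ for the Euler genus of a graph $G$, $\gamma(G)$ for its orientable genus, and $n$ for its number of vertices plus edges. Let $\mathbb N_g$, for $g\ge1$, be the nonorientable surface of Euler genus $g$.

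### Previous results

**Exact algorithms.** Computing the genus is NP-hard [Th]. Mohar [Mo] gave a linear-time algorithm for each fixed surface. Kawarabayashi, Mohar and Reed [KMR] announced time $2^{O(g)}n$ in an extended abstract. Colin de Verdière and Magnard [CM] note that details are missing there. They give a fully proved $2^{\mathrm{poly}(g)}n^2$ algorithm, which extends to two-dimensional complexes.

**Approximation.** Whether Euler genus has a constant-factor approximation is a long-standing question [CS, KS1]. For general graphs, Kawarabayashi and Sidiropoulos [KS1] compute an embedding of Euler genus $O(g^{256}\log^{189}n)$, which gives ratio $n^{1-\delta}$ for a small $\delta>0$. A polylogarithmic ratio is known for bounded-degree graphs [KS2], and an approximation scheme is known for dense graphs [JM].

**Excluded minors.** Each surface has finitely many excluded minors [AH, RS]. Seymour bounded their size by a double exponential in $g$. Houdaigoui and Kawarabayashi improved this to a quasi-polynomial [HK1] and then to $g^{2+o(1)}$ [HK2]. The lower bound recorded there is $\Omega(g)$.

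### New results

**Theorem A.** There are an absolute constant $c_0$ and a deterministic algorithm that, given any graph $G$, computes in time $O(n)$ a minor $G^*$ without isolated vertices such that:

1. $\mathrm{eg}(G^*)=\mathrm{eg}(G)$, and $G^*$ embeds in exactly the same nonorientable surfaces as $G$;
2. $|E(G^*)|\le c_0\,\mathrm{eg}(G)$.

Any embedding of $G^*$ can be lifted in time $O(n\log^2n)$ to an embedding of $G$ of no larger Euler genus.

To our knowledge, not even a polynomial kernel was known.

**Corollary B.** Euler genus can be approximated within the factor $c_0$ in time $O(n)$. An embedding of Euler genus at most $c_0\,\mathrm{eg}(G)$ can be found in time $O(n\log^2 n)$.

**Corollary C.** For $g\ge1$, the largest excluded minor for $\mathbb N_g$ has $\Theta(g)$ vertices and edges. The same holds for the class of graphs of Euler genus at most $g$.

**Corollary D.** The Euler genus $g$ and the nonorientable genus of a graph can be computed in time $2^{O(g)}+O(n)$. Optimal embeddings can be found in time $2^{O(g)}+O(n\log^2n)$.

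Theorem A and Corollary C are false for orientable genus. A projective-planar graph of face-width $k\ge3$ has orientable genus $\lfloor k/2\rfloor$ [FHRR], and the minor-minimal ones have $\Theta(k^2)$ edges [Ra]. For even $k$ they are excluded minors of quadratic size. Theorem A nevertheless leads to the following result.

**Theorem E.** There is a randomized polynomial-time $O(\sqrt{\log n})$-approximation algorithm for orientable genus, which also outputs an embedding. Assuming the Unique Games Conjecture, approximating orientable genus within any constant factor is NP-hard.

The constant $c_0$ is very large. The algorithm of Theorem A uses one fixed table of replacement rules, which we prove to be finite but do not list.

### Method and credit

We study planar subgraphs attached to the rest of the graph at $b$ vertices.

Section 3 shows that an edge at depth $\Omega(\log b)$ in such a subgraph is irrelevant, whatever the rest of the graph is. Logarithmic bounds on nested cycles appear in [KS2, HK1], and [HK2] proves a version for excluded minors that depends only on the size of a separator.

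Section 4 shows that these subgraphs have finitely many behaviours for each $b$. It is modelled on the sparse embeddings of [CM] and on Archdeacon's work on amalgamations [Ar]. Unlike the bound in [CM], ours does not depend on the surface.

Sections 5 and 6 deduce that an irreducible such subgraph has $O(b)$ edges, and then prove Theorem A. They use ideas from obstruction bounds [LA], kernelization and small representatives [FLST, BST], and reduction algorithms [ACPS]. Section 7 treats orientable genus. We use neither the graph minor theorem nor any earlier embedding algorithm.

## 2. Preliminaries

Graphs may have loops and parallel edges. Surfaces are closed and connected, and drawings have no crossings. See [MT] for standard facts.

### Embeddings

An edge has two ends and two sides, hence four *flags*. Let $\alpha$ be the perfect matching that pairs the two flags on each side of an edge. Let $\beta$ pair the two flags at each end.

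An *embedding* is a third perfect matching $\Pi$, whose pairs are called *corners*, such that the flags at each non-isolated vertex form a single cycle of $\beta\cup\Pi$. This cycle is the *vertex cycle*. The *faces* are the cycles of $\alpha\cup\Pi$, and each isolated vertex also counts as a face. Put
$$\chi(\Pi)=|V|-|E|+\#\text{faces},\qquad \mathrm{eg}(\Pi)=2\cdot\#\text{components}-\chi(\Pi).$$
In particular, $\mathrm{eg}(\Pi)\le|E|$.

Direct every vertex cycle. An edge is *positive* if $\alpha$ joins the head of each of its two $\beta$-pairs to the tail of the other, and *negative* otherwise. A cycle is *one-sided* if it has an odd number of negative edges. The embedding is *orientable* if it has no one-sided cycle, or equivalently if $\alpha\cup\beta\cup\Pi$ is bipartite.

The *cost* of an embedding or surface of Euler genus $g$ is $2g+1$ if it is orientable and $2g$ otherwise. An embedding describes a drawing in a surface of the same cost, obtained as a connected sum over the components.

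Conversely, a drawing of a graph $H$ in a surface $\Sigma$ induces an embedding whose cost is at most that of $\Sigma$. Its Euler genus, written $h(H)$, is the rank of the mod 2 intersection form on the cycle space of $H$. Hence vertex-disjoint subgraphs $H_i$ of $H$ satisfy
$$\sum_i h(H_i)\le h(H)\le \mathrm{eg}(\Sigma).\tag{1}$$

Let $\nu(G)$ be the minimum cost of an embedding of $G$. Then $\mathrm{eg}(G)=\lfloor\nu(G)/2\rfloor$, and $G$ embeds in $\mathbb N_g$ if and only if $\nu(G)\le2g$. So part 1 of Theorem A says that $\nu(G^*)=\nu(G)$.

### Polyhedral embeddings

The *radial graph* has the vertices and faces as its nodes, with one edge for each corner. *Radial distance* is distance in this graph. The *face-width* is the least number of points in which a noncontractible closed curve meets the graph.

An embedding is *polyhedral* if the graph is simple and 3-connected, and either the surface is the sphere or the face-width is at least 3. In that case faces are bounded by induced cycles, and two face boundaries meet in at most a vertex or an edge [MT, §5.5].

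For a face $f$ of a polyhedral embedding, let $B(f)$ be the union of the boundaries of all faces that share a vertex with $f$. It contains every edge incident with the boundary cycle $\partial f$. If $f$ and $f'$ have radial distance more than 6, then $B(f)$ and $B(f')$ are disjoint.

**Lemma 1.** In every embedding of $B(f)$ of Euler genus 0, the cycle $\partial f$ bounds a face.

*Proof.* For each face $f'\ne f$ that meets $f$, the graph $\partial f'-V(\partial f)$ is a path. Consecutive such faces around $f$ share an edge leaving $\partial f$, so their paths intersect. Thus $B(f)-V(\partial f)$ is connected, and in the sphere it lies on one side of $\partial f$. Since $\partial f$ has no chord, the other side is a face. ∎

### Pieces and contexts

A *piece* is a graph $P$ with a set $T$ of *terminals*. It is planar if the graph $P$ is planar; the terminals need not lie on a common face. A *minor* of a piece is obtained by deleting edges, deleting isolated nonterminals, and contracting non-loop edges that have a nonterminal end. Terminals keep their names.

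A *context* consists of a graph $Q$, a map $\phi:T\to V(Q)$, and a set of *frozen* corners. The map need not be injective. The frozen corners are a subset of some embedding of $Q$, and they omit at least one corner at each non-isolated vertex of $\phi(T)$. They are needed only for lifting embeddings.

Form $P\oplus Q$ by identifying each $t\in T$ with $\phi(t)$. An embedding is *admissible* if it contains the frozen corners. Let $\nu(P,Q)$ be the minimum cost of an admissible embedding of $P\oplus Q$, and call an embedding that attains it *optimal*. Passing to a minor of $P$ cannot increase $\nu(P,Q)$.

Pieces $P,P'$ with the same terminals are *equivalent* if $\nu(P,Q)=\nu(P',Q)$ for all contexts. A piece is *reducible* if it is equivalent to a proper minor of itself. Because $\phi$ need not be injective, identifying terminals of a reducible piece gives a reducible piece.

A vertex set $U$ of a graph $G$ is *connected* if it is nonempty and $G[U]$ is connected. Let $N(U)$ be its set of neighbours outside $U$. For connected $U$, let $G\langle U\rangle$ be the piece on $U\cup N(U)$ that consists of the edges with an end in $U$ and has terminals $N(U)$. Such a piece is a *bridge*.

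A piece $P$ is *reduced* if it is simple and $P\langle U\rangle$ is irreducible for every connected set $U$ of nonterminals.

**Lemma 2.** Let $P$ be a planar piece with $b$ terminals.

(a) If $Q$ has an admissible embedding of Euler genus $g$, then $P\oplus Q$ has one of Euler genus at most $g+2b$.

(b) Suppose that $P$ is a bridge. If $b\le1$, or if $T=\{u,v\}$ and $P+uv$ is planar, then $P$ is reducible.

*Proof.* (a) Embed $P$ with Euler genus 0. Identify each $t$ with $\phi(t)$ by splicing their vertex cycles at unfrozen corners. Each identification loses one vertex and at most one face, and it creates no component.

(b) If $b\le1$, then $P$ can be drawn in a small disc, at an unfrozen corner when necessary. So it is equivalent to the edgeless graph on $T$. In the other case, $P$ can be drawn in a thin neighbourhood of an edge $uv$, so it is equivalent to that edge. ∎

## 3. Deep edges are irrelevant

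**Lemma 3.** Let $P$ be a piece with at most $b$ terminals, drawn in the sphere. Let $C$ be a cycle bounding a closed disc $D$ that contains no terminal. Put $K=P\cap D$, and form $K^+$ by adding a vertex $\infty$ outside $D$ adjacent to every vertex of $C$. Suppose that $K^+$ is simple and 3-connected.

Let $J=\lceil15\ln(b+2)\rceil$, and let $x\in V(K)$ have radial distance more than $8J$ from $V(C)$ in $K^+$. Then $P-e$ is equivalent to $P$ for every edge $e$ at $x$.

*Proof.* Suppose that $\nu(P,Q)>\nu(P-e,Q)$ for some context, and put $G=P\oplus Q$. Draw $G-e$ in the surface $\Sigma$ of an optimal embedding, and let $g=\mathrm{eg}(\Sigma)$. All values $h(\cdot)$ refer to drawings in $\Sigma$.

Every admissible embedding of $G$ has Euler genus at least $g$. By (1) and Lemma 2(a),
$$h(K-e)+h(Q)\le g\le h(Q)+2b.$$
Hence $h(K-e)\le2b$.

The *level* of a vertex or face of $K^+$ is its radial distance from $x$. Let $K_s$ be the subgraph of $K-e$ induced by the vertices of level at most $s$, and put $h_s=h(K_s)$. We prove that
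$$h_{r+4}+2\ \ge\ \tfrac{15}{14}\,(h_{r-4}+2)\qquad\text{for } r=4,12,\dots,8J-4.\tag{2}$$
This gives $h_{8J}+2\ge2(15/14)^J\ge2(b+2)$, which contradicts $h(K-e)\le 2b$. Fix $r$.

**Step 1: a ring of faces.** The edges between levels $r$ and $r+2$ separate $x$ from $\infty$. A minimal separating subset is dual to a cycle $\omega$ of the dual graph. Draw $\omega$ in the sphere so that it meets the radial graph only at nodes. It separates $x$ from $\infty$, and its faces have level $r+1$.

Call a face $f$ of $\omega$ *good* if $\partial f$ bounds a face of the embedding of $G-e$, and *bad* otherwise. The vertices of $B(f)$ have levels in $[r-2,r+4]$. So $B(f)$ is contained in $K_{r+4}$, is disjoint from $K_{r-4}$, and contains all edges of $G$ incident with $\partial f$. By Lemma 1, $h(B(f))\ge1$ whenever $f$ is bad.

Choose a maximal family $z_1,\dots,z_k$ of bad faces at pairwise radial distance more than 6. By (1),
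$$h_{r+4}\ge h_{r-4}+k.\tag{3}$$

Remove from each good face a small open disc, away from $\omega$ and the radial graph. The drawing of $G-e$ in $\Sigma$ extends injectively over these punctured faces, by mapping each one to a thin collar along its facial cycle.

**Step 2: there is a bad face.** Suppose that $k=0$. Let $\Delta$ be the closed disc bounded by $\omega$ that contains $x$. A thin annulus in $\Delta$ along $\omega$ lies in the punctured good faces and the edges crossed by $\omega$. It therefore has a copy in $\Sigma$.

Erase from $\Sigma$ the part of $G-e$ that comes from the interior of $\Delta$. Redraw all of $G\cap\Delta$ in the annulus, keeping $\omega$ fixed. This is possible because $\Delta$ minus a small disc disjoint from $G$ is an annulus. We obtain an admissible drawing of $G$ in $\Sigma$, a contradiction. Hence $k\ge1$.

**Step 3: a curve with few ports.** Let $f_1,\dots,f_s$ be the bad faces in cyclic order on $\omega$. Choose a radial path $p_j$ of length at most 6 from $f_j$ to some $z_i$. Its nodes have levels in $[r-2,r+4]$.

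Let $W_j$ be the walk that follows $p_j$ backwards, then $\omega$ from $f_j$ to $f_{j+1}$, and then $p_{j+1}$. The mod 2 sum of these walks is $\omega$. Viewed as edges on $\{z_1,\dots,z_k\}$, they form a closed trail, which decomposes into cycles of length at most $k$.

One of these cycles gives a closed walk that winds an odd number of times around $x$ in the sphere minus $\infty$. That walk contains a simple cycle $\lambda$ separating $x$ from $\infty$.

The walk uses at most $2k$ of the radial paths. Together these contain at most $k+3\cdot2k=7k$ faces, which we call *special*. Every other face on the walk is good. The cycle $\lambda$ contains a special face, since otherwise it would equal $\omega$ and have only good faces.

The special faces cut $\lambda$ into $t\le7k$ arcs. Each arc is of one of two kinds, and we define its *port* accordingly.

- It consists of two radial edges through a vertex. Its port is that vertex.
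- It is a subpath of $\omega$ whose internal faces are good. Its port is the closed subarc from its first crossing with $G$ to its last, which may be a single point.

The ports are disjoint and cover $G\cap\lambda$.

**Step 4: surgery.** Let $\Delta$ be the closed disc bounded by $\lambda$ that contains $x$. Since $\lambda$ avoids the wheel formed by $C$ and $\infty$, the disc $\Delta$ lies in the interior of $D$. Shortest radial paths from $x$ to vertices of $K_{r-4}$ avoid $\lambda$, and $\lambda$ crosses no edge of $K_{r-4}$. So $K_{r-4}$ lies in the interior of $\Delta$, as does the interior of $e$.

Let $A$ be the union of $G\setminus\operatorname{int}\Delta$ and the ports. Let $A'$ be the union of $G\cap\Delta$ and the ports. These are graphs that intersect exactly in the ports, and their union contains $G$.

By the end of Step 1, $A$ is drawn in $\Sigma$, disjointly from $K_{r-4}$. Thus $h(A)\le g-h_{r-4}$.

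In $\Sigma$, each port lies on the boundary of a small closed disc that meets $A$ only in that port. This is clear for a single point. For a longer port, take a thin strip along its $\Delta$-side, through the good faces and crossed edges. These discs lie in a regular neighbourhood of $A$. They are therefore also present in the surface $\Sigma_A$ of the induced embedding of $A$, which has Euler genus $h(A)$.

The graph $A'$ is drawn in the sphere, and it has similar discs just outside $\Delta$. Remove the interiors of the $t$ discs from $\Sigma_A$ and from the sphere. Glue corresponding boundary circles by homeomorphisms that restrict to the identity on the ports.

The result is a surface of Euler genus $h(A)+2t-2$ containing a drawing of $G$. The drawing is admissible, because nothing changed near $Q$. Therefore
$$g\le g-h_{r-4}+14k-2.$$
So $k\ge(h_{r-4}+2)/14$, and (3) gives (2). ∎

The gluing in Step 4 may turn an orientable surface into a nonorientable one. This is why the argument does not apply to orientable genus.

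**Lemma 4.** A reduced planar piece with at most $b\ge2$ terminals has treewidth $O(\sqrt b\log b)$.

*Proof.* A planar graph of treewidth $w$ has a grid minor of side $\Omega(w)$ [RST]. Suppose that the treewidth of $P$ exceeds a large constant times $J\sqrt{b+1}$. Disjoint subgrids then give $b+1$ disjoint closed discs in a drawing of $P$ in the sphere. Each disc contains a vertex surrounded by $4J+1$ disjoint nested cycles, the outermost of which bounds the disc.

One of these discs contains no terminal. Define $C,K,K^+$ for this disc as in Lemma 3. Its central vertex has radial distance more than $8J$ from $V(C)$.

We claim that $K^+$ is 3-connected. Otherwise, let $S$ be a smallest separating set, so $|S|\le2$. The wheel on $C$ and $\infty$ is 3-connected, so some component $U$ of $K^+-S$ avoids it. By minimality, every vertex of $S$ has a neighbour in every component. Thus $N(U)=S$. If $S=\{u,v\}$, a path through another component shows that $P\langle U\rangle+uv$ is planar. In all cases Lemma 2(b) makes $P\langle U\rangle$ reducible, a contradiction.

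In particular, $K$ is connected. Let $U'$ be the component of $P-T$ that contains it. By Lemma 3, $P\langle U'\rangle$ is reducible, again a contradiction. ∎

## 4. Finitely many behaviours

A corner of an embedding of $P\oplus Q$ is *mixed* if it joins a flag of $P$ to a flag of $Q$.

**Lemma 5.** If $P$ has $b$ terminals, then in every context some optimal embedding has at most $16b^2$ mixed corners.

*Proof.* Take an optimal embedding with the fewest mixed corners. A *passage* is a portion $q_1p_1\cdots p_2q_2$ of a face in which $q_1,q_2$ are flags of $Q$ and the flags between them belong to $P$. Each passage has two mixed corners, and each mixed corner belongs to one passage. None of the changes below removes a frozen corner.

*Passages with both ends at one vertex $v$.* Suppose that such a passage exists and that $v$ has a third mixed corner. Replace $p_1q_1,p_2q_2$ by $p_1p_2,q_1q_2$. This splits a face in two. If the flags at $v$ still form one cycle, the cost has decreased, which is impossible.

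So the directed vertex cycle has split into two directed cycles, each containing one new corner. The third mixed corner lies on one of them. Splice the two cycles, respecting directions, at this mixed corner and at the new corner of the other cycle. This loses at most one face. It replaces one mixed and one unmixed corner by one corner of each kind.

Overall, the Euler genus has not increased, no edge has changed sign, and there are two fewer mixed corners. This is a contradiction. Hence each vertex carries at most one such passage.

*Passages between distinct vertices $u,v$.* If the embedding is nonorientable, fix a one-sided cycle $Z$. Its $\beta$-pairs divide each vertex cycle into at most two sectors. Classify the mixed corners at a vertex by their sector and by whether they are directed from $P$ to $Q$. There are at most four classes.

Suppose that 17 passages join $u$ to $v$. Then two of them, $q_1p_1\cdots p_2q_2$ and $q_1'p_1'\cdots p_2'q_2'$, have the same class at $u$ and the same class at $v$. Replace their four mixed corners by
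$$p_1p_1',\quad q_1q_1',\quad p_2p_2',\quad q_2q_2'.$$
At each of $u$ and $v$, this reverses a segment of the vertex cycle inside one sector. So we still have an embedding, and $Z$, if present, is still one-sided.

At most two faces were destroyed. At least two were created, since the $P$-parts of the two passages now form a face by themselves. The cost has not increased and there are fewer mixed corners, a contradiction.

Thus there are at most $b+16\binom b2\le8b^2$ passages. ∎

**Lemma 6.** For each $b$, the planar bridges with terminal set $\{1,\dots,b\}$ fall into finitely many equivalence classes.

*Proof.* Let $\Pi$ be an admissible embedding of $P\oplus Q$ with $k$ mixed corners. Call the $P$-flags of these corners *loose*, and number them $1,\dots,k$. Let $\Pi_P$ be the set of corners with both flags in $P$. The *trace* of $\Pi$ records the following data, where all matchings are restricted to the flags of $P$:

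1. the partition of $T$ induced by $\phi$, and the class at which each loose flag lies;
2. the two pairings of the loose flags given by the paths of $\beta\cup\Pi_P$ and of $\alpha\cup\Pi_P$;
3. the set of 2-colourings of the loose flags that extend to proper 2-colourings of $\alpha\cup\beta\cup\Pi_P$;
4. the integer $y=|V(P)\setminus T|-|E(P)|+\#\{\text{cycles of }\alpha\cup\Pi_P\}$.

Suppose that an embedding $\Pi'$ for another bridge $P'$, in any context, has the same trace. Substitute $\Pi'_{P'}$ for $\Pi_P$ in $\Pi$, matching loose flags by number. By items 1 and 2, the result is an admissible embedding of $P'\oplus Q$. Items 2 and 4 preserve $\chi$, and item 3 preserves orientability. The number of components is unchanged because bridges are connected. So the cost is unchanged.

Now let $\Pi$ be optimal with $k\le16b^2$, and let $\Pi_Q$ be the embedding it induces on $Q$. By (1) and Lemma 2(a),
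$$0\le\mathrm{eg}(\Pi)-\mathrm{eg}(\Pi_Q)\le2b.$$
The numbers of components of $P\oplus Q$ and $Q$ differ by at most $b+1$. Hence $|\chi(\Pi)-\chi(\Pi_Q)|\le4b+2$. Moreover,
$$\chi(\Pi)-\chi(\Pi_Q)=y+F_1-F_2,$$
where $F_1\le k$ counts the faces of $\Pi$ with a mixed corner, and $F_2\le k+b$ counts the faces of $\Pi_Q$ that are not faces of $\Pi$. Therefore $|y|\le16b^2+5b+2$.

Only finitely many traces satisfy these bounds on $k$ and $y$. By the substitution argument, two planar bridges that realize the same set of such traces are equivalent. ∎

## 5. Reduced planar pieces have linear size

**Lemma 7.** The size of a reduced planar piece is bounded by a function of its number of terminals.

*Proof.* We first find numbers $L(w)$ with the following property. In a reduced planar piece, every strictly increasing chain of connected sets of nonterminals, each with at most $w$ neighbours, has fewer than $L(w)$ members.

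We can take $L(0)=2$. For $w\ge1$, let $M$ exceed the number of classes in Lemma 6 for $w$ terminals, and put $L(w)=M\,L(w-1)$. Suppose that a chain of length $L(w)$ exists, and divide it into blocks of $M$ consecutive members. For one block $U_1\subsetneq\dots\subsetneq U_M$, consider the graph induced by $(U_M\cup N(U_M))\setminus U_1$.

Suppose that this graph has $w$ disjoint paths from $N(U_1)$ to $N(U_M)$. Each $N(U_i)$ meets every path, so it consists of exactly one vertex from each. Label the terminals of $P\langle U_i\rangle$ by these paths. For $i<j$, contracting the path segments from $N(U_i)$ to $N(U_j)$ shows that $P\langle U_i\rangle$ is a proper minor of $P\langle U_j\rangle$. Two of these $M$ bridges are equivalent, contradicting that $P$ is reduced.

By Menger's theorem, a set $S$ of fewer than $w$ vertices therefore separates $N(U_1)$ from $N(U_M)$ in that graph. The component $U$ of $P-S$ containing $U_1$ satisfies $U_1\subseteq U\subseteq U_M$ and $N(U)\subseteq S$. Taking one such set from each block contradicts the choice of $L(w-1)$. This proves the property.

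Now let $P$ have $b$ terminals, and put $w=\mathrm{tw}(P)+b$. By Lemma 4, $w$ is bounded in terms of $b$. Given an ordering of the nonterminals, let $U_v$ be the component containing $v$ in the graph induced by $v$ and the earlier nonterminals. By the elimination-order characterization of treewidth, some ordering has $|N(U_v)|\le w$ for all $v$.

The sets $U_v$ form a rooted forest under inclusion. Its roots are the components of $P-T$, and the children of $U_v$ are the components of $U_v-v$. Its height is less than $L(w)$.

Among the roots, or among the children of one node, at most two sets have the same neighbourhood. Indeed, Lemma 2(b) excludes a set with at most one neighbour, and it excludes two sets with the same neighbourhood of size two. Three sets with three common neighbours would give a $K_{3,3}$ minor.

All these neighbourhoods lie in $T$, or in $N(U_v)\cup\{v\}$. So there are at most $2^{w+2}$ roots, and each node has at most $2^{w+2}$ children. This bounds the number of vertices, and $P$ is simple. ∎

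**Proposition 8.** There is an absolute constant $c_1$ such that every reduced planar piece with $b$ terminals has at most $c_1b$ edges.

*Proof.* For $b\le1$ there are no edges, by Lemma 2(b). For real $b\ge2$, let $s(b)$ be the maximum number of edges of a reduced planar piece with at most $b$ terminals. It is finite by Lemma 7.

By Lemma 4 and the balanced separator property of treewidth, such a piece has a separation of order at most $\sigma(b)=O(\sqrt b\log b)$ with at most $2b/3$ terminals strictly on each side. Each side is a reduced planar piece once the separator vertices are made terminals. Hence, for some $\theta\in[1/3,2/3]$,
$$s(b)\le s\big(\theta b+\sigma(b)\big)+s\big((1-\theta)b+\sigma(b)\big).$$

Choose $b_0\ge6$ so that $2\sigma(b)\le0.1\,b^{3/4}$ for $b\ge b_0$. Choose $c_1$ so that $s(b)\le c_1(b-b^{3/4})$ on $[2,b_0]$. We extend this inequality to all $b$ by induction on $\lceil b\rceil$.

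For $b>b_0$, both arguments in the recurrence lie in $[2,b-1]$. Also $\theta^{3/4}+(1-\theta)^{3/4}>1.1$. Therefore
$$s(b)\le c_1\big(b+2\sigma(b)-1.1\,b^{3/4}\big)\le c_1(b-b^{3/4}).\qquad∎$$

## 6. The kernel and its consequences

We use two separator theorems.

- A graph with $N$ vertices and Euler genus $g$ can be made planar by deleting $O(\sqrt{gN})$ vertices [DV; see also Ep].
- For every $\varepsilon>0$, one can delete at most $\varepsilon N$ vertices from a planar graph with $N$ vertices so that every remaining component has $O(\varepsilon^{-2})$ vertices [LT].

**Proposition 9.** There are absolute constants $R,c_2$ with the following property. Let $G$ be a simple graph with $m$ edges and no isolated vertices. Let $Z$ be the union of all connected sets $U$ for which $G\langle U\rangle$ is reducible and has at most $R$ edges. Then
$$m\le c_2\big(\mathrm{eg}(G)+|Z|\big).$$

*Proof.* Put $g=\mathrm{eg}(G)$ and $\varepsilon=1/(4c_1+2)$. In an embedding of Euler genus $g$, replace each vertex of degree $d$ by a path on $d$ vertices, attaching its edges in cyclic order. This gives a graph $H$ with $2m$ vertices, maximum degree at most 3, and Euler genus at most $g$.

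Apply the two separator theorems to $H$, deleting the edges at the chosen vertices instead of the vertices themselves. Use the inequality $\sqrt{gm}\le\delta m+g/\delta$ with $\delta$ small. We obtain absolute constants $R,c$ and a set $X$ of at most $\varepsilon m+cg$ edges such that every component of $H-X$ is planar and has at most $R$ edges. Define $Z$ using this $R$.

In each component, contract the remaining edges of the replacement paths. This gives simple planar graphs $P_i$. Each vertex of $P_i$ comes from a subpath of the path of some vertex $v$ of $G$. Make it a terminal if that subpath contains an end of an edge of $X$, or if $v\in Z$. A subpath containing no end of an edge of $X$ is the whole path of $v$. So there are at most $2|X|+|Z|$ terminals in total.

A nonterminal of $P_i$ is a vertex of $G-Z$ together with all its incident edges. Thus, for a connected set $U$ of nonterminals, $G\langle U\rangle$ arises from $P_i\langle U\rangle$ by identifying terminals, and it has at most $R$ edges. If $P_i\langle U\rangle$ were reducible, we would have $U\subseteq Z$, which is false.

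So every $P_i$ is reduced. Proposition 8 gives
$$m\le|X|+c_1(2|X|+|Z|)\le m/2+(2c_1+1)cg+c_1|Z|.\qquad∎$$

### Proof of Theorem A

Fix a table containing every reducible bridge with at most $R$ edges, together with an equivalent proper minor of it. This table is finite and independent of the input. Repeat the following round.

1. Delete loops, all but one edge of each parallel class, and isolated vertices. Let $m$ be the number of remaining edges.
2. List all connected sets $U$ for which $G\langle U\rangle$ is in the table. Let $Z$ be their union.
3. If $|Z|\le m/(2c_2)$, output the current graph.
4. Otherwise, greedily choose a maximal family of listed sets that are pairwise disjoint and nonadjacent. Replace each of their bridges by its minor from the table.

**Correctness.** The replacements in step 4 do not affect one another. Every operation takes a minor and preserves $\nu$; for a replacement, use the context $G-U$ with no frozen corners. When the algorithm stops, Proposition 9 gives $m\le2c_2\,\mathrm{eg}(G)$. So we can take $c_0=2c_2$.

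**Running time.** If $G\langle U\rangle$ has at most $R$ edges, then $|U\cup N(U)|\le R+1$ and every vertex of $U$ has degree at most $R$. So each vertex lies in $O(1)$ such sets, and a round takes linear time, using bucket sorting in step 1.

Each chosen set meets or is adjacent to $O(1)$ listed sets. By maximality, step 4 therefore chooses $\Omega(|Z|)=\Omega(m)$ sets. Each replacement removes at least one edge. The sizes decrease geometrically, and the total time is $O(n)$.

**Lifting.** Undo the $O(n)$ operations in reverse order. Restoring a loop, a parallel edge or an isolated vertex is immediate.

To undo a replacement of $P$ by $P'$, let $Q$ be the rest of the graph. Freeze all current corners between flags of $Q$, except one at each terminal that has edges in $Q$ but none in $P'$. This is a context. By equivalence, $P\oplus Q$ has an admissible embedding whose cost is at most the current cost.

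Only $O(1)$ flags lie outside the frozen corners, so we can try all ways of matching them at their vertices. Whether a candidate is an embedding, and its cost, are determined by the numbers of components of four graphs: $\beta\cup\Pi$, $\alpha\cup\Pi$, $\alpha\cup\beta\cup\Pi$, and the bipartite double cover of the last.

Each trial changes $O(1)$ edges of these graphs. Deterministic dynamic connectivity [HLT] maintains the component counts in amortized time $O(\log^2n)$ per change. Thus lifting takes time $O(n\log^2n)$ and never increases the cost. ∎

### Proof of Corollary B

Every embedding of $G^*$ has Euler genus at most $|E(G^*)|$. Hence
$$\mathrm{eg}(G)\le|E(G^*)|\le c_0\,\mathrm{eg}(G).$$
Output $|E(G^*)|$, and lift an arbitrary embedding of $G^*$. ∎

### Proof of Corollary C

Let $G$ be an excluded minor for either class. Then $G^*$ is also outside the class, so $G^*=G$. Adding an edge increases Euler genus by at most 2, so $|E(G)|\le c_0(g+2)$. For the lower bound, the disjoint union of $g+1$ copies of $K_5$ is an excluded minor for both classes. ∎

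### Proof of Corollary D

By Theorem A, it suffices to find a minimum-cost embedding of a graph with $m$ edges and no isolated vertices in time $2^{O(m)}$. We use the rank-based method of [BCKN].

Try all $4^m$ ways of directing the $\beta$-pairs. Each choice fixes the signs of the edges, and hence orientability. Allow only corners that join a head to a tail at the same vertex. It remains to maximize the number of faces.

Index a basis of $\mathbb F_2^{2m}$ by the $\beta$-pairs. Give each flag $p$ the basis vector $u_p$ of its pair, except that one chosen flag at each vertex gets $u_p=0$. For a matching $A$ of allowed corners, put
$$w(A)=\bigwedge_{pq\in A}(u_p+u_q).$$
This is an element of the exterior algebra, which has dimension $4^m$.

A perfect matching $A$ is an embedding if and only if $w(A)\ne0$. Indeed, a cycle of $\beta\cup A$ that avoids the chosen flags gives a linear dependence. A single cycle at each vertex gives independent vectors.

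Call $A$ *partial* if every component of $\alpha\cup A$ is a cycle or a single $\alpha$-pair, except for at most one longer path. Every perfect matching can be built through partial matchings, one corner at a time, by tracing its faces.

The *state* of a partial matching is its set of covered flags together with its number of cycles. There are $2^{O(m)}$ states. The covered flags determine the ends of the longer path. So the state determines which corners can be added, and which state results.

Process the states by increasing number of covered flags. For each state, keep a family of partial matchings whose vectors $w(A)$ form a basis for the span of the vectors of all reachable matchings in that state. Adding a fixed corner acts linearly on $w(A)$. It therefore suffices to extend the kept matchings and apply Gaussian elimination.

A state that covers all flags has a nonempty basis exactly when it contains an embedding. Choose such a state with the most cycles. The total time is $2^{O(m)}$. ∎

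## 7. Orientable genus

For an embedding $\Pi$, let $\tau(\Pi)$ be the minimum number of vertices that meet all one-sided cycles.

**Proposition 10.** Let $\Pi$ be any embedding of $G$, and let $g=\mathrm{eg}(\Pi)$.

(a) Given a vertex set $X$ that meets all one-sided cycles, one can find in polynomial time an orientable embedding of $G$ of orientable genus at most $2g+\frac32|X|$.

(b) $\tau(\Pi)\le8\gamma(G)+12g$.

*Proof.* We ignore isolated vertices. A *colouring* is a 2-colouring of the flags that is proper on $\alpha\cup\beta$. Its *defect* is the set of monochromatic corners of $\Pi$.

Vertex cycles and faces have even length, so a defect is an even subgraph of the radial graph. The radial graph has one quadrilateral face for each edge of $G$. Switching the four colours on an edge adds the boundary of that quadrilateral to the defect. Thus the defects form exactly one mod 2 homology class, in a homology group of dimension $g$.

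The vertices of $G$ incident with a defect $S$ meet all one-sided cycles. To see this, direct the other vertex cycles so that each $\beta$-pair goes from colour 0 to colour 1. All edges between those vertices are then positive. Hence
$$\tau(\Pi)\le|S|/2.\tag{4}$$

**Shortening a defect.** Suppose that all nodes of a defect $S$ are within radial distance $d$ of a set $Y$ of nodes. We claim that one can find in polynomial time a defect of size at most
$$(2d+1)(|Y|+g).\tag{5}$$

Fix a shortest path from each node of $S$ to $Y$. Extend each edge of $S$ along these paths to a walk of length at most $2d+1$ with both ends in $Y$. Since $S$ is even, these walks sum to $S$ modulo 2.

View the walks as edges of a multigraph on $Y$. While more than $|Y|+g$ remain, its cycle space has dimension more than $g$. Some nonempty subfamily then sums to a null-homologous cycle. Find it by linear algebra and discard it. The remaining walks still sum to a defect, which proves (5).

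**Proof of (a).** Direct the vertex cycles outside $X$ so that all edges of $G-X$ are positive. At those vertices, colour tails 0 and heads 1, and extend this to a colouring. Its defect uses only corners at $X$. By (5) with $d=1$, we find a colouring whose defect $S$ has size at most $3(|X|+g)$.

Delete the corners in $S$. Each affected vertex cycle breaks into properly coloured paths, each with one end of each colour. Join these paths into one cycle using bichromatic corners.

The new embedding is orientable, and every face without a corner in $S$ survives. Its Euler genus is at most $g+|S|\le4g+3|X|$, which proves (a).

**Proof of (b) for polyhedral $\Pi$.** Let $\Pi'$ be an orientable embedding of genus $\gamma=\gamma(G)$. Call a face $f$ of $\Pi$ *good* if $\partial f$ bounds a face of $\Pi'$, and *bad* otherwise.

If $f$ is bad, then $B(f)$ has positive genus in $\Pi'$, by Lemma 1. Let $Y$ be a maximal set of bad faces at pairwise radial distance more than 6. By (1), $|Y|\le\gamma$.

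Each edge lies on two faces of $\Pi$ with different boundary cycles. So we may rename the sides of the edges in $\Pi'$ so that every good face has the same flags and corners in both embeddings.

A proper 2-colouring of $\alpha\cup\beta\cup\Pi'$ then has a defect in $\Pi$ that uses only corners of bad faces. Its nodes are within radial distance 7 of $Y$. By (5) and (4), $\tau(\Pi)\le8(\gamma+g)$.

**Proof of (b) in general.** Suppose that some component has Euler genus $g'\ge1$ and face-width at most 2. Delete the at most two vertices on a noncontractible simple closed curve that otherwise avoids the graph.

What remains of the component is drawn in a surface of smaller Euler genus, or in two surfaces of positive Euler genera with sum $g'$. By (1), the sum of $\max(0,2\,\mathrm{eg}-1)$ over the embedded components decreases. This sum is initially at most $2g$. So after deleting at most $4g$ vertices, every component has Euler genus 0 or face-width at least 3.

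Components of Euler genus 0 have no one-sided cycles. For the others we use a theorem of Robertson and Vitray ([RV]; see [MT, §5.5]). All noncontractible cycles lie in one block. That block arises from a polyhedrally embedded graph $G_0$ by replacing edges with connected planar graphs, each drawn in a disc and attached at the two ends of the edge.

Thus $G_0$ is a minor of the component, and each one-sided cycle contains all vertices of some one-sided cycle of $G_0$. Apply the polyhedral case to each $G_0$ and sum, using (1) for $\Pi$ and for a minimum orientable embedding of $G$. This gives $\tau(\Pi)\le4g+8(\gamma(G)+g)$. ∎

### Proof of Theorem E

**Algorithm.** Corollary B gives an embedding $\Pi$ of Euler genus $g\le2c_0\gamma(G)$. By Proposition 10(b), $\tau(\Pi)=O(\gamma(G))$.

Computing $\tau(\Pi)$ is an instance of Min 2CNF Deletion. For each vertex $v$, use variables $a_v$ and $b_v$, meaning that $v$ is kept with its direction unchanged or reversed. Add the clause $a_v\vee b_v$ with weight 1. For each edge, add two clauses of weight $n+1$ that forbid the choices making it negative.

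The randomized $O(\sqrt{\log n})$-approximation for Min 2CNF Deletion [ACMM] yields a set of $O(\gamma(G)\sqrt{\log n})$ vertices that meets all one-sided cycles. Now apply Proposition 10(a).

**Hardness.** Min UnCut asks for the least number $u$ of edges whose deletion makes a graph $H$ bipartite. Under the Unique Games Conjecture, it is NP-hard to approximate $u$ within any constant factor [KKMO]. We may assume that $u\ge1$ and that $H$ has no isolated vertices. Put $m=|E(H)|$ and $L=100m$.

For each vertex of degree $d$, draw in a disc a cylindrical grid with $dL$ columns and $mL+1$ concentric rings. For each edge of $H$, join the two discs by a twisted band carrying $L$ disjoint edges. Each such edge joins the outer ends of two columns, and each column is used once.

This gives a graph $G$ with an embedding $\Pi$ of Euler genus at most $m$. A cycle is one-sided exactly when it uses an odd number of band edges.

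We claim that $\tau(\Pi)=Lu$. For the upper bound, delete one end of every edge in $u$ suitable bands. For the lower bound, delete any set of fewer than $Lu$ vertices. Every grid keeps an intact ring. Call a band edge together with its two columns a *strand*. The strands are disjoint, so fewer than $u$ bands have all their strands hit. The other bands contain an odd cycle of $H$, and their intact strands and rings give a one-sided cycle.

Proposition 10 now gives
$$\frac{Lu}{10}\le\frac{Lu-12m}{8}\le\gamma(G)\le2m+\frac32Lu\le2Lu.$$
So a constant-factor approximation of $\gamma(G)$ would give one of $u$. ∎

## References

- [ACMM] A. Agarwal, M. Charikar, K. Makarychev, Y. Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. STOC 2005.
- [ACPS] S. Arnborg, B. Courcelle, A. Proskurowski, D. Seese. An algebraic theory of graph reduction. *J. ACM*, 1993.
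- [AH] D. Archdeacon, P. Huneke. A Kuratowski theorem for nonorientable surfaces. *J. Combin. Theory B*, 1989.
- [Ar] D. Archdeacon. The nonorientable genus is additive. *J. Graph Theory*, 1986.
- [BCKN] H. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. *Inform. Comput.*, 2015.
- [BST] J. Baste, I. Sau, D. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.*, 2023.
- [CM] É. Colin de Verdière, T. Magnard. An FPT algorithm for the embeddability of graphs into two-dimensional simplicial complexes. arXiv:2107.06236.
- [CS] C. Chekuri, A. Sidiropoulos. Approximation algorithms for Euler genus and related problems. arXiv:1304.2416.
- [DV] H. Djidjev, S. Venkatesan. Planarization of graphs embedded on surfaces. WG 1995.
- [Ep] D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.
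- [FHRR] J. Fiedler, J. Huneke, R. Richter, N. Robertson. Computing the orientable genus of projective graphs. *J. Graph Theory*, 1995.
- [FLST] F. Fomin, D. Lokshtanov, S. Saurabh, D. Thilikos. Bidimensionality and kernels. SODA 2010.
- [HK1] S. Houdaigoui, K. Kawarabayashi. A quasi-polynomial bound for the minimal excluded minors for a surface. arXiv:2510.15212.
- [HK2] S. Houdaigoui, K. Kawarabayashi. An almost quadratic bound for the minimal excluded minors for a surface. arXiv:2604.02796.
- [HLT] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
- [JM] Y. Jing, B. Mohar. Efficient polynomial-time approximation scheme for the genus of dense graphs. arXiv:2011.08049.
- [KKMO] S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.
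- [KMR] K. Kawarabayashi, B. Mohar, B. Reed. A simpler linear time algorithm for embedding graphs into an arbitrary surface and the genus of graphs of bounded tree-width. FOCS 2008.
- [KS1] K. Kawarabayashi, A. Sidiropoulos. Beyond the Euler characteristic: approximating the genus of general graphs. arXiv:1412.1792.
- [KS2] K. Kawarabayashi, A. Sidiropoulos. Polylogarithmic approximation for Euler genus on bounded degree graphs. STOC 2019.
- [LA] J. Lagergren, S. Arnborg. Finding minimal forbidden minors using a finite congruence. ICALP 1991.
- [LT] R. Lipton, R. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.*, 1980.
- [Mo] B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. *SIAM J. Discrete Math.*, 1999.
- [MT] B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.
- [Ra] S. Randby. Minimal embeddings in the projective plane. *J. Graph Theory*, 1997.
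- [RS] N. Robertson, P. Seymour. Graph minors. VIII. A Kuratowski theorem for general surfaces. *J. Combin. Theory B*, 1990.
- [RST] N. Robertson, P. Seymour, R. Thomas. Quickly excluding a planar graph. *J. Combin. Theory B*, 1994.
- [RV] N. Robertson, R. Vitray. Representativity of surface embeddings. In *Paths, Flows, and VLSI-Layout*, Springer, 1990.
- [Th] C. Thomassen. The graph genus problem is NP-complete. *J. Algorithms*, 1989; and Triangulating a surface with a prescribed graph. *J. Combin. Theory B*, 1993.
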